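\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathcal T}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\beff}{\beta_{\mathrm{eff}}}
\newcommand{\nn}[1]{[\![#1]\!]}
\newcommand{\step}[1]{\smallskip\noindent\emph{Step #1:}}

\title{Coulomb's law and Wilson loop asymptotics based on effective multipoles for four dimensional $U(1)$ lattice gauge theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study two static charges at distance $R$ in compact $U(1)$ gauge theory on $\Z^4$, with the Villain action at weak coupling. Guth and Fr\"ohlich--Spencer showed that their energy stays bounded. We prove that it obeys Coulomb's law with a renormalized coupling constant, up to an error $O(R^{-3+\varepsilon})$. We also determine the expectation of large polygonal Wilson loops up to a factor $1+o(1)$: after a perimeter and a corner renormalization, it converges to that of the free Maxwell field.

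The proof treats the magnetic monopoles as a random dielectric medium. It uses an idea from the work of Lu, Otto and Wang \cite{LOW} on artificial boundary conditions: a localized charge interacts with distant regions through effective multipoles, while the randomness of those regions is damped by a central limit factor.
\end{abstract}

\section{Introduction and Main Results}

Consider the cubical complex $\Z^4$, with a reference orientation on each cell. A $p$-form is a real function on the $p$-cells. We write $d$ for the coboundary and $d^*$ for its adjoint in the $\ell^2$ product $(\cdot,\cdot)$. For a lattice cube $\Lambda$, let $\Lambda_p$ be the set of all $p$-cells in $\Lambda$ (free boundary condition), or of those not contained in $\partial\Lambda$ (zero boundary condition). The $U(1)$ gauge theory with Villain action is the probability measure on $\theta\in[-\pi,\pi)^{\Lambda_1}$, extended by zero, with density proportional to
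\begin{equation}\label{villain}
\prod_{x\in\Lambda_2}\ \sum_{m\in\Z}\exp\Bigl(-\frac\beta2\bigl(d\theta(x)+2\pi m\bigr)^2\Bigr).
\end{equation}
A \emph{loop current} is a finitely supported integer $1$-form $j$ with $d^*j=0$. Every closed lattice path defines one. Let $W_\Lambda(j)$ be the expectation of $\exp(\mathrm i(j,\theta))$, and let $W(j)$ be its limit as $\Lambda\to\Z^4$.

For $z\in\Z^3\setminus\{0\}$, fix a lattice path from $0$ to $z$. Let $j_{z,T}$ be the current of the loop that goes straight from $(0,0)$ to $(0,T)$, along the path to $(z,T)$, straight to $(z,0)$, and back along the path. The energy of two static charges $\pm k\in\Z$ at $0$ and $z$ is
\begin{equation}\label{defV}
V_k(z):=-\lim_{T\to\infty}\frac1T\log W(kj_{z,T}).
\end{equation}

Guth \cite{Gut} and Fr\"ohlich and Spencer \cite{FS} proved that Wilson loops obey a perimeter law for large $\beta$, so that the charges are not confined. This regime is called the Coulomb phase. Does Coulomb's law hold in it? The physical picture \cite{BMK,Car} is that the monopoles form a dilute gas of small loops, which acts like a dielectric and only changes the constant in front of $1/|z|$. Perimeter bounds, including the sharper one of Garban and Sep\'ulveda \cite{GS}, locate $V_k(z)$ in an interval whose length does not shrink as $|z|\to\infty$. They therefore do not detect this term. Our first result identifies it.

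\begin{theorem}\label{thm:coulomb}
For every $\varepsilon>0$ there is $\beta_0$ such that the following holds for $\beta\ge\beta_0$. The limit $W$ exists, is positive, and is the same for both boundary conditions, and the limit \eqref{defV} exists. There are numbers $\beff>0$ and $(\mu_k)_{k\in\Z}$ such that
\[
\Bigl|V_k(z)-2\mu_k+\frac{k^2}{4\pi\beff|z|}\Bigr|\le \frac{C}{|z|^{3-\varepsilon}}\qquad\text{for all }z\in\Z^3\setminus\{0\}.
\]
Here $C$ depends only on $k$ and $\varepsilon$, and $|\beta/\beff-1|\le\exp(-c\beta)$ for a universal $c>0$.
\end{theorem}

Thus the interaction is asymptotically isotropic and quadratic in the charge. The Green function of $\Z^3$ already differs from $1/(4\pi|z|)$ at order $|z|^{-3}$, so we do not expect an exponent above $3$.

The same constants govern loops of general shape. A \emph{polygon} $\gamma$ is a finite union of disjoint, oriented, self-avoiding closed lattice paths. Its sides are its maximal straight segments. Let $|\gamma|$ be its length, $n(\gamma)$ its number of corners, and $j_{L\gamma}$ the current of its dilation by $L\in\mathbb N$. Summing over ordered pairs of distinct parallel sides, and then over sides, we define the renormalized Maxwell energy
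\[
I(\gamma):=\sum_{s\ne s'}\int_s\int_{s'}\frac{\mathrm dx\cdot\mathrm dy}{|x-y|^2}-2\sum_s\log|s|.
\]

\begin{theorem}\label{thm:loops}
In the setting of Theorem \ref{thm:coulomb} there are numbers $(\nu_k)_{k\in\Z}$ such that for every polygon $\gamma$, as $L\to\infty$,
\[
\log W(kj_{L\gamma})=-\mu_kL|\gamma|+n(\gamma)\Bigl(\frac{k^2\log L}{4\pi^2\beff}+\nu_k\Bigr)-\frac{k^2}{8\pi^2\beff}I(\gamma)+O(L^{-1+\varepsilon}).
\]
\end{theorem}

This gives the continuum limit of multiplicatively renormalized Wilson loops, and of their products over disjoint loops, at fixed coupling. To our knowledge neither the Coulomb term nor this limit had been established. Both results concern the Villain action at large $\beta$. We do not treat the Wilson action or the rest of the Coulomb phase.

\smallskip
Let us explain what we take from \cite{LOW}. Building on \cite{BGO,LO,GO}, that paper analyzes the field of a localized charge in a linear random medium in dimension $D$. The medium at distance $R$ matters through a homogenized multipole expansion, up to fluctuations that carry the central limit (CLT) factor $R^{-D/2}$. This factor is obtained from a semigroup representation of the correctors and their approximate locality. Here the medium is nonlinear, it has long-range correlations, and the charges deform it along entire curves. In exchange its contrast is small. We prove the required analogues directly, and use no theorem of \cite{LOW}.

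\subsection*{Related Works}

In three dimensions the Villain theory confines at every coupling \cite{GM}. In four dimensions, Driver \cite{Dri} proved convergence to a renormalized free field on the current sector. That result concerns smeared fields rather than Wilson loops. For the gauge group $\Z_2$, see Chatterjee \cite{Cha}. For renormalization group results on dipole gases, see \cite{GK}.

The closest earlier work is that of Dario and Wu \cite{DW}. They used quantitative homogenization to find the asymptotics of the two-point function of the Villain \emph{spin} model in dimension at least three, with a small algebraic gain in the error. Their sources are two points. Ours are extended, so that terms of order one must be separated from a diverging perimeter term. The passage from topological defects to a convex model, Lemma \ref{lem:dual} below, is not new in substance. It follows \cite{FS,KK,Bau,DW}, and we include a proof of the version we need.

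The link between convex gradient models and homogenization is due to Naddaf and Spencer \cite{NS}. Couplings of Langevin dynamics were used in \cite{FuS,AD}, and Calder\'on--Zygmund expansions at small contrast in \cite{CS}. Isolating a long step in a perturbation series is an idea of Bourgain \cite{Bou}, see also \cite{KL}. Duerinckx, Lemm and Pagano \cite{DLP} combined it with Gaussian calculus, and Lemma \ref{lem:B} adapts that method to our medium.

\section{Ideas Behind the Results}

We identify cells with their centers and set
\[
g_a(x):=(1+|x|)^{-a},\qquad \kappa(x):=\exp(-|x|).
\]
Throughout, $\varepsilon$ is small and $\beta$ is large depending on $\varepsilon$. Constants in $\lesssim$ may depend on $\varepsilon$ but not on $\beta$. An exponent $a\pm$ stands for $a\pm C\varepsilon$, where the numerical constant $C>0$ may increase from line to line. This happens finitely often, so it suffices to prove the theorems with errors $|z|^{-3+}$ and $L^{-1+}$. Standard facts are collected in Appendix \ref{app:facts}.

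\subsection{The Vacuum as a Random Medium}

Let $G=(-\Delta)^{-1}$, where $-\Delta=dd^*+d^*d$ acts componentwise. On square summable $2$-forms, $P=dGd^*$ and $Q=1-P$ are orthogonal projections. Put
\[
\Gamma:=Q-\tfrac1{32}d^*d=Q\bigl(1+\tfrac1{32}\Delta\bigr),\qquad \Sigma:=\Gamma^{1/2}.
\]
In a cube, let $d_\Lambda$ be the compression of $d$ to forms on the sets $\Lambda_p$. Let $P_\Lambda$ and $Q_\Lambda$ project $2$-forms onto $\operatorname{ran}d_\Lambda$ and $\ker d_\Lambda^*$, and put $\Gamma_\Lambda=Q_\Lambda-\frac1{32}d_\Lambda^*d_\Lambda$ and $\Sigma_\Lambda=\Gamma_\Lambda^{1/2}$. These operators are extended by zero outside $\Lambda_2$. Since $\|d\|^2\le16$, we have $0\le\Gamma_\Lambda\le1$ and $0\le\Gamma\le1$.

Summing over the monopoles leaves a weakly perturbed Gaussian field.

\begin{lemma}\label{lem:dual}
There is $c>0$ such that, for large $\beta$ and $\delta:=\exp(-c\beta)$, there are even smooth functions $U_\Lambda$ on $\R^{\Lambda_2}$ with
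\begin{equation}\label{Ubounds}
|\partial_xU_\Lambda|\le\delta,\quad|\partial_x\partial_yU_\Lambda|\le\delta\kappa(x-y),\quad|\partial_x\partial_y\partial_wU_\Lambda|\le\delta\kappa(x-y)\kappa(x-w)
\end{equation}
and with the following properties. Let $j=d^*S$ for a finitely supported integer $2$-form $S$, let $\Lambda$ contain a neighborhood of its support, and put $h_\Lambda=\beta^{-1/2}P_\Lambda S$. Then, for a standard Gaussian vector $\chi$,
\begin{equation}\label{convexrep}
W_\Lambda(j)=\exp\bigl(-\tfrac12\|h_\Lambda\|_2^2\bigr)\,\frac{\E\exp(-U_\Lambda(\Sigma_\Lambda\chi+h_\Lambda))}{\E\exp(-U_\Lambda(\Sigma_\Lambda\chi))}.
\end{equation}
As $\Lambda\to\Z^4$, each derivative in \eqref{Ubounds} converges uniformly in its argument. The limits $U',U'',U'''$ do not depend on the boundary condition and commute with the symmetries of $\Z^4$.
\end{lemma}

We sample this field by a dynamics in an auxiliary time $t\in\R$. Let $\eta=(\eta_t(x))$ consist of independent stationary Ornstein--Uhlenbeck processes with covariance $\exp(-|t-t'|)$, one for each $2$-cell. Its Cameron--Martin space is $\mathcal H=\ell^2(\mathcal H_0)$, where $\mathcal H_0$ is that of a single process. Since the variance is one, $\sup_t|\zeta_t|\le\|\zeta\|_{\mathcal H_0}$. Define
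\[
(\T f)_t:=\int_0^\infty\exp(-s)\,\Gamma f_{t-s}\ud s,\qquad(\T^*f)_t:=\int_0^\infty\exp(-s)\,\Gamma f_{t+s}\ud s.
\]
Given a field $\omega=(\omega_t(x))$ and $h\in L^\infty(\R;\ell^2)$, let $u[h]$ be the solution in that space of
\begin{equation}\label{response}
u=h-\T\tau(u),\qquad\tau(u):=U'(\omega+u)-U'(\omega).
\end{equation}
It exists and is unique because $\tau$ has Lipschitz constant $C\delta$ on $\ell^2$. We view $u$ as the field produced by the applied field $h$ in the medium $\omega$.

\begin{proposition}\label{prop:medium}
There is a field $\omega=\omega(\eta)$, whose dependence on $\eta$ commutes with time shifts, lattice symmetries and the change of sign, with the following properties. For every loop current $j$ the limit $W(j)$ exists and, with $h=\beta^{-1/2}dGj$,
\begin{equation}\label{Wformula}
-\log W(j)=\frac12\|h\|_2^2+\int_0^1\E\bigl(h,\tau(u[sh])\bigr)\ud s.
\end{equation}
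Moreover, for every $\zeta\in\mathcal H$, at each time and almost surely,
\begin{equation}\label{shift}
\omega(\eta+\zeta)-\omega(\eta)=u[\Sigma\zeta].
\end{equation}
\end{proposition}

As in \eqref{Wformula}, we omit the time in expectations of stationary quantities.

\subsection{Homogenized Coupling and Effective Multipoles}

Split $\tau(u)=bu+N(u)$ with $b:=U''(\omega)$. For any finitely supported real $1$-form $j$, set
\[
h_j:=\beta^{-1/2}dGj,\qquad u_j:=u[h_j],\qquad v_j:=(1+\T b)^{-1}h_j,\qquad v_j^*:=(1+\T^*b)^{-1}h_j.
\]
We write $h_e$ and $v_e^*$ when $j$ is the indicator of an edge $e$. The linear response $v_j$ homogenizes in the following sense.

\begin{proposition}\label{prop:linear}
There are a number $\bar b$ with $|\bar b|\lesssim\delta$ and a kernel $K$, commuting with lattice symmetries, such that
\begin{gather}
\E(h_{j'},bv_j)=\bar b\,(h_{j'},h_j)+(j',Kj),\qquad|K(e,e')|\lesssim g_{4-}(e-e'),\label{lin1}\\
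|\E v_j-h_j|\lesssim g_{4-}*|j|,\label{lin2}\\
\E[v_j^2]\lesssim g_7*(\E v_j)^2.\label{lin3}
\end{gather}
The pointwise bounds \eqref{lin2} and \eqref{lin3} also hold for $v_j^*$.
\end{proposition}

We define $\beff:=\beta/(1+\bar b)$. Estimate \eqref{lin3} is our form of the CLT damping. It says that the random field is small wherever its mean is small on a neighborhood, even if it is much larger far away.

We say that $j$ has \emph{growth $M$} if $\sum_{|e-x|\le r}|j(e)|\le Mr$ for all $x$ and all $r\ge1$. Define
\begin{equation}\label{defA}
A(e;j):=\frac12(Kj)(e)+\int_0^1\E\bigl(v_e^*,N(u_{sj})\bigr)\ud s.
\end{equation}

\begin{proposition}\label{prop:local}
The function $A$ is odd in $j$ and commutes with lattice symmetries. Every loop current satisfies
\begin{equation}\label{structure}
-\log W(j)=\frac{(j,Gj)}{2\beff}+\sum_ej(e)A(e;j).
\end{equation}
If $j$ and $j'$ have growth $M$, then
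\begin{equation}\label{Alocal}
|A(e;j)-A(e;j')|\lesssim(1+M)\sum_{e'}g_{3-}(e-e')\,|j(e')-j'(e')|.
\end{equation}
\end{proposition}

The kernel $G$ decays like $|x|^{-2}$. By \eqref{Alocal}, the deformation of the medium near a charge acts at a distance almost as weakly as a dipole, and the coefficient of $G$ does not depend on $j$. If $j=j'$ within distance $r$ of $e$, a dyadic summation gives
\begin{equation}\label{Alocal2}
|A(e;j)-A(e;j')|\lesssim_M r^{-2+}.
\end{equation}
This already yields Theorem \ref{thm:coulomb} with error $|z|^{-2+}$. For the sharper error we show that the dipole contribution of a straight line cancels by symmetry. That step needs \eqref{lin3}.

\section{Strategy of the Proof}

\subsection{Semigroup Representation and Deterministic Estimates}

Let $\tilde b_t$ be measurable, possibly random, operators with $|\tilde b_t(x,y)|\le\delta\kappa(x-y)$. Expanding the resolvent gives
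\begin{equation}\label{neumann}
\bigl((1+\T\tilde b)^{-1}f\bigr)_{t_0}=\sum_{n\ge0}(-1)^n\int_{t_0>t_1>\dots>t_n}\exp(t_n-t_0)\,\Gamma\tilde b_{t_1}\cdots\Gamma\tilde b_{t_n}f_{t_n}\ud t_1\cdots\mathrm dt_n .
\end{equation}
Each time integral is taken against a probability measure. The kernel of $\Gamma$ is not summable, so the products need some care. With $p=8/\varepsilon$ and its dual exponent $p'$, put
\[
\nn Z:=\|Z\|_{\ell^p\to\ell^p}+\|Z\|_{\ell^{p'}\to\ell^{p'}}+\sup_{x,y}\frac{|Z(x,y)|}{g_4(x-y)}.
\]
Then $\nn\Gamma+\nn\Sigma\lesssim1$ by (A2), and $\nn{\tilde b_t}\lesssim\delta$.

\begin{lemma}\label{lem:chain}
For any operators $Z_1,\dots,Z_n$ on $2$-forms,
\[
|Z_n\cdots Z_1(x,y)|\lesssim n^5\,g_{4-\varepsilon}(x-y)\prod_{i}\nn{Z_i}.
\]
\end{lemma}

For a random field $f$ and $q\in\{2,\infty\}$, let $|f|_q(x):=\sup_t\|f_t(x)\|_{L^q(\mathbb P)}$.

\begin{corollary}\label{cor:det}
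Let $\mathcal S$ be one of $(1+\T\tilde b)^{-1}$, $(1+\T\tilde b)^{-1}\T$, $(1+\T\tilde b)^{-1}\Sigma$, or the same with $\T^*$ in place of $\T$. Then
\begin{equation}\label{resolvent}
|\mathcal Sf|_q\lesssim g_{4-\varepsilon}*|f|_q.
\end{equation}
Moreover, with $\rho_j:=g_{3-\varepsilon}*|j|$,
\begin{equation}\label{pointwise}
\begin{gathered}
|v_j|_\infty+|v_j^*|_\infty\lesssim\rho_j,\qquad|u_j-u_{j'}|_\infty\lesssim\rho_{j-j'},\\
|N(u_j)-N(u_{j'})|_\infty\lesssim(\rho_j+\rho_{j'})\,\rho_{j-j'}.
\end{gathered}
\end{equation}
\end{corollary}

If $j$ has growth $M$ but infinite support, then $\rho_j$ is still bounded. By \eqref{pointwise} and \eqref{Alocal}, the quantities $u_j,v_j,v_j^*$ and $A(\cdot\,;j)$ are then defined as pointwise limits along truncations of $j$. By dominated convergence, \eqref{lin2}, \eqref{lin3}, \eqref{defA}, \eqref{Alocal}, \eqref{Alocal2} and \eqref{pointwise} remain valid for such $j$.

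\subsection{Approximate Locality and CLT Cancellations}

Let $D_w$ be the Malliavin derivative with respect to the path $\eta_\cdot(w)$. It takes values in $\mathcal H_0$, whose norm we denote by $|\cdot|$. The medium depends on the noise in an approximately local way.

\begin{lemma}\label{lem:sens}
Almost surely,
\[
|D_w\omega_t(x)|\lesssim g_{4-\varepsilon}(x-w),\qquad|D_wb_t(x,y)|\lesssim\delta\,\kappa(x-y)\,g_{4-\varepsilon}(x-w).
\]
\end{lemma}

Let $\Pi:=1-\E$, acting on everything to its right. On deterministic, time independent $f\in\ell^2$ define
\begin{equation}\label{defB}
Bf:=\sum_{n\ge0}(-1)^n\,\E\bigl[b(\T\Pi b)^nf\bigr].
\end{equation}
This operator commutes with lattice symmetries, and we will see that it maps $\E v_j$ to $\E[bv_j]$. Lemma \ref{lem:chain} only bounds its kernel by $g_{4-\varepsilon}$. Stochastic cancellations make the kernel summable, with two finite moments.

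\begin{lemma}\label{lem:B}
We have $|B(x,y)|\lesssim\delta\,g_7(x-y)$. The same holds with $\T^*$ in place of $\T$.
\end{lemma}

The logical order is Lemma \ref{lem:dual}, Proposition \ref{prop:medium}, the four statements of this section, Propositions \ref{prop:linear} and \ref{prop:local}, and the theorems. We present the proofs of the theorems first.

\section{Proofs}

\subsection{Proof of Theorem \ref{thm:coulomb}}

The claims on $W$ and $\beff$ follow from Propositions \ref{prop:medium} and \ref{prop:linear}, after decreasing $c$. In this proof and the next, constants may depend on $k$. Put $R=|z|$.

\step1 Reduction to straight lines. Let $j^\circ$ be the current $k$ along $\{0\}\times\Z$, and let $j^\pm:=j^\circ-j^\circ(\cdot\mp(z,0))$. Let $\mathsf S$ be the slab of cells with $x_4\in\{0,\frac12\}$, and put $a(j):=\sum_{e\in\mathsf S}j(e)A(e;j)$. We apply \eqref{structure} to $kj_{z,T}$. The function $A$ is bounded by \eqref{Alocal}, and \eqref{Alocal2} applies away from the two ends of the loop. Hence the limit \eqref{defV} exists, and
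\[
V_k(z)=\frac{k^2}{\beff}\bigl(G_3(0)-G_3(z)\bigr)+a(j^+),
\]
where $G_3$ is the Green function of $\Z^3$. In particular $V_k$ is bounded, so we may assume that $R$ is large. Define
\begin{equation}\label{defmu}
\mu_k:=\frac{k^2G_3(0)}{2\beff}+a(j^\circ).
\end{equation}
By (A3) it suffices to show that $a(j^+)=2a(j^\circ)+O(R^{-3+})$.

For $j\in\{j^\circ,j^\pm\}$, invariance in $x_4$ lets us move the restriction to $\mathsf S$ from the edge to the $2$-cell in the absolutely convergent double sum coming from \eqref{defA}:
\[
a(j)=\frac12\sum_{e\in\mathsf S}j(e)(Kj)(e)+\int_0^1\sum_{x\in\mathsf S}\E\bigl[v_j^*(x)N(u_{sj})(x)\bigr]\ud s.
\]
In the first term, the interaction between the two lines of $j^+$ is $O(R^{-3+})$ by \eqref{lin1}. Now fix $s\in[0,1]$. For $\bullet\in\{\circ,+,-\}$ write $u^\bullet=u_{sj^\bullet}$, $N^\bullet=N(u^\bullet)$ and $\psi^\bullet=v^*_{j^\bullet}$. It remains to prove, uniformly in $s$, that
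\begin{equation}\label{goal}
\sum_{\mathsf S}\E[\psi^+N^+]-2\sum_{\mathsf S}\E[\psi^\circ N^\circ]=O(R^{-3+}).
\end{equation}

The majorants below depend only on $\bar x=(x_1,x_2,x_3)$. On such functions, convolution with $g_a$ is bounded by a multiple of the three dimensional convolution with $g_{a-1}$. We denote the latter convolution by $\star$, and evaluate $g_a$ at $\bar x$ for the rest of this proof. Put $\rho_\circ=g_{2-}(\bar x)$ and $\rho_\pm=g_{2-}(\bar x\mp z)$.

\step2 The field of a symmetric distant pair. Let $\tilde j=j^++j^--2j^\circ$, which consists of two equal charges at $\pm z$. We claim that
\begin{equation}\label{sigma}
|v_{\tilde j}|_2+|v^*_{\tilde j}|_2\lesssim\sigma:=\min\Bigl\{1,\frac{1+|\bar x|}R\Bigr\}(\rho_++\rho_-).
\end{equation}
For $|\bar x|\ge R/2$ this follows from \eqref{pointwise}.

The nonzero components of $h_{\tilde j}$ are multiples of the first differences of $G_3(\cdot-z)+G_3(\cdot+z)$. This function is even, and its second differences are $O(R^{-3})$ for $|\bar x|\le3R/4$. Its first differences are therefore $O((1+|\bar x|)R^{-3})$ there. By \eqref{lin2},
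\[
|\E v_{\tilde j}(x)|\lesssim(1+|\bar x|)R^{-3+}\qquad\text{for }|\bar x|\le 3R/4.
\]
Elsewhere we use $|\E v_{\tilde j}|\lesssim\rho_++\rho_-$, which is square summable over $\mathsf S$. For $|\bar x|\le R/2$, estimate \eqref{lin3} now gives
\[
\E[v_{\tilde j}(x)^2]\lesssim R^{-6+}\sum_{y\in\mathsf S}g_6(\bar x-\bar y)(1+|\bar y|)^2+R^{-6}\lesssim(1+|\bar x|)^2R^{-6+}.
\]
The same argument applies to $v^*_{\tilde j}$, which proves \eqref{sigma}. Note that $\kappa*\sigma\lesssim\sigma$. Splitting the sum at $|\bar x|=R/2$, we also find
\begin{equation}\label{sigmasum}
\sum_{\mathsf S}g_{4-}\,\sigma\lesssim R^{-3+}.
\end{equation}

\step3 A second difference. Let $w=u^++u^--2u^\circ$ and $b^\circ=U''(\omega+u^\circ)$. By \eqref{Ubounds}, \eqref{pointwise} and Taylor's formula,
\[
\tau(u^+)+\tau(u^-)-2\tau(u^\circ)=b^\circ w+r,\qquad|r|_\infty\lesssim\rho_+^2+\rho_-^2,
\]
and $|(b^\circ-b)(x,y)|\lesssim\rho_\circ(x)\kappa(x-y)$. In particular,
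\begin{equation}\label{Theta}
N^++N^--2N^\circ=(b^\circ-b)w+r.
\end{equation}
Equation \eqref{response} gives $w+\T(b^\circ w+r)=sh_{\tilde j}=s(1+\T b)v_{\tilde j}$. Therefore
\[
w=sv_{\tilde j}-(1+\T b^\circ)^{-1}\T\bigl(r+s(b^\circ-b)v_{\tilde j}\bigr).
\]
We apply \eqref{resolvent} to this identity for truncated currents, remove the truncation by dominated convergence, and then use \eqref{sigma}. The result is
\[
|w|_2\lesssim\sigma+g_{3-}\star(\rho_+^2+\rho_-^2+\rho_\circ\sigma).
\]
Since $g_{4-}\star g_{3-}\lesssim g_{3-}$, it follows from \eqref{sigmasum} that
\begin{equation}\label{wsum}
\sum_{\mathsf S}g_{4-}|w|_2\lesssim\sum_{\mathsf S}g_{4-}\,\sigma+\sum_{\mathsf S}g_{3-}\,(\rho_+^2+\rho_-^2+\rho_\circ\sigma)\lesssim R^{-3+}.
\end{equation}

\step4 Cancellation of the dipole. By \eqref{pointwise}, $|\psi^+N^+|\lesssim(\rho_\circ+\rho_+)^3$. So the cells outside the two balls $|\bar x|<R/2$ and $|\bar x-z|<R/2$ contribute $O(R^{-3+})$ to the first sum in \eqref{goal}. Translation by $-z$ followed by a change of sign maps $j^+$ to $j^-$, and the second ball to the first. Likewise, the second sum in \eqref{goal} may be restricted to $\mathsf B:=\mathsf S\cap\{|\bar x|<R/2\}$. Up to $O(R^{-3+})$, the left side of \eqref{goal} is thus the sum over $\mathsf B$ of the expectation of
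\[
\psi^+N^++\psi^-N^--2\psi^\circ N^\circ
=\psi^\circ(N^++N^--2N^\circ)+v^*_{\tilde j}N^\circ+\sum_\pm(\psi^\pm-\psi^\circ)(N^\pm-N^\circ).
\]
On $\mathsf B$ we have $\rho_\pm\lesssim R^{-2+}$ and $\rho_\pm\lesssim\rho_\circ$. By \eqref{Theta}, \eqref{sigma} and \eqref{pointwise}, this sum is bounded by a multiple of
\[
\sum_{\mathsf S}g_{4-}|w|_2+\sum_{\mathsf S}g_{4-}\,\sigma+R^{-4+}\sum_{\mathsf B}\rho_\circ .
\]
The first two terms are $O(R^{-3+})$ by \eqref{wsum} and \eqref{sigmasum}. So is the third, since $\sum_{\mathsf B}\rho_\circ\lesssim R^{1+}$. This proves \eqref{goal}. \qed

\subsection{Proof of Theorem \ref{thm:loops}}

We expand the two terms of \eqref{structure}. Note that $\gamma$ has $n(\gamma)$ sides.

\step1 The quadratic term. The operator $G$ does not couple perpendicular edges. By (A3), a side of length $\ell$ interacts with itself through
\[
\sum_{|t|<\ell}(\ell-|t|)G(0,t)=\ell G_3(0)-\sum_{t\in\Z}\min\{|t|,\ell\}G(0,t)=\ell G_3(0)-\frac{\log\ell}{2\pi^2}+c_0+O(\ell^{-1}),
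\]
where $c_0$ is a constant. Distinct parallel sides of $L\gamma$ are at distance at least $L$. Their interaction is a Riemann sum for the corresponding integral, with error $O(L^{-1})$. Hence
\[
(j_{L\gamma},Gj_{L\gamma})=G_3(0)L|\gamma|+n(\gamma)\Bigl(c_0-\frac{\log L}{2\pi^2}\Bigr)+\frac{I(\gamma)}{4\pi^2}+O(L^{-1}).
\]

\step2 The local term. Let $j'$ be the current $k$ along two perpendicular half lines that form one corner. Let $a_i=j'(e)A(e;j')$, where $e$ is the $i$-th edge from the corner. By symmetry and oddness, $a_i$ depends neither on the half line nor on the position and orientation of the corner. By \eqref{Alocal2}, $a_i=a(j^\circ)+O(i^{-2+})$.

Now let $j=kj_{L\gamma}$, and let $e$ be the $i$-th edge from the nearer end of its side. Within distance $L/4$ of $e$, the current $j$ agrees with a one-corner current. So $j(e)A(e;j)=a_i+O(L^{-2+})$, and
\[
\sum_ej(e)A(e;j)=a(j^\circ)L|\gamma|+2n(\gamma)\sum_{i\ge1}\bigl(a_i-a(j^\circ)\bigr)+O(L^{-1+}).
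\]
In view of \eqref{defmu}, the theorem follows with $\nu_k=-\frac{k^2c_0}{2\beff}-2\sum_i(a_i-a(j^\circ))$. \qed

\subsection{Proof of Proposition \ref{prop:medium}}

\step1 Finite volume. For a $2$-form $h$ on $\Lambda$, the equation
\begin{equation}\label{finitevol}
\omega_\Lambda^h=h+\Sigma_\Lambda\eta-\T_\Lambda U'_\Lambda(\omega_\Lambda^h),
\end{equation}
where $\T_\Lambda$ is defined with $\Gamma_\Lambda$, is a contraction for $\omega^h_\Lambda-\Sigma_\Lambda\eta\in L^\infty(\R;\ell^2)$. Its solution is adapted and stationary in time. Put
\[
\chi_t=\eta_t-\int_0^\infty\exp(-s)\,\Sigma_\Lambda U_\Lambda'(\omega^h_{\Lambda,t-s})\ud s\qquad\text{on }\Lambda_2 .
\]
Then $\omega^h_\Lambda=\Sigma_\Lambda\chi+h$, and $\chi$ is a stationary solution of the Langevin equation for the uniformly convex potential $\frac12\|\chi\|_2^2+U_\Lambda(\Sigma_\Lambda\chi+h)$. So $\chi_t$ has the corresponding Gibbs law, and \eqref{convexrep} gives
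\begin{equation}\label{Wfinite}
-\log W_\Lambda(j)=\frac12\|h_\Lambda\|_2^2+\int_0^1\E\bigl(h_\Lambda,U'_\Lambda(\omega_\Lambda^{sh_\Lambda})\bigr)\ud s.
\end{equation}
Write $\omega_\Lambda=\omega^0_\Lambda$ and $F_\Lambda=U_\Lambda'(\omega_\Lambda)$. Since $U_\Lambda$ is even, $\E F_\Lambda=0$. By (A4) and \eqref{Ubounds} we obtain the CLT bound
\begin{equation}\label{clt}
\E(f,F_\Lambda)^2\le\|f\|_2^2\qquad\text{for all deterministic }f\in\ell^2.
\end{equation}
In particular, \eqref{finitevol} gives $\E\omega_\Lambda(x)^2\le4$.

\step2 Convergence of the medium. Take any sequence of cubes tending to $\Z^4$, each with either boundary condition. For finitely supported forms $\alpha,\alpha'$ and large $\Lambda$ we have $P_\Lambda d\alpha=d\alpha$ and $P_\Lambda d^*\alpha'=0$. The forms $d\alpha+d^*\alpha'$ are dense in $\ell^2$, since there are no square summable harmonic forms. Hence $P_\Lambda$, $\Gamma_\Lambda$ and $\Sigma_\Lambda$ converge strongly to $P$, $\Gamma$ and $\Sigma$. Together with \eqref{clt}, this gives for each $x$
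\[
\omega_\Lambda(x)-\omega_{\Lambda'}(x)=-\T(F_\Lambda-F_{\Lambda'})(x)+o(1)\qquad\text{in }L^2(\mathbb P).
\]
For $r\ge1$ let
\[
E(r):=\limsup_{\Lambda,\Lambda'}\Bigl(\sum_{|x|\le r}\E|\omega_\Lambda(x)-\omega_{\Lambda'}(x)|^2\Bigr)^{1/2}\le Cr^2 .
\]
Split $F_\Lambda-F_{\Lambda'}$ at a radius $r'\ge2r$. By \eqref{clt} and $|\Gamma(x,y)|\lesssim g_4(x-y)$, the outer part contributes at most $C(r')^{-2}$ in $L^2(\mathbb P)$ at each $|x|\le r$. For the inner part we use $\|\Gamma\|\le1$, the bounds \eqref{Ubounds}, and $U'_\Lambda\to U'$. It contributes at most $C\delta E(2r')+C\exp(-r'/2)$ to $E(r)$. Thus
\[
E(r)\le C\delta E(2r')+C(r/r')^2 .
\]
Take $r'=2r$ and iterate. Since $16C\delta<1$, this shows that $E$ is bounded. Letting $r'\to\infty$ then gives $\sup E\le C\delta\sup E$, so $E=0$.

Hence $\omega_{\Lambda,t}(x)$ converges in $L^2(\mathbb P)$, uniformly in $t$. Let $\omega$ be a jointly measurable version of the limit. Interlacing two sequences shows that it does not depend on the sequence or on the boundary conditions. The symmetries follow, since the construction with zero boundary condition commutes with them.

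\step3 Convergence of the response. Suppose that deterministic forms $h_{\Lambda,t}$ are uniformly bounded in $\ell^2$ and converge to $h_t$ for each $t$. Let $u_\Lambda$ solve
\[
u=h_\Lambda-\T_\Lambda\tau_\Lambda(u),\qquad \tau_\Lambda(u)=U_\Lambda'(\omega_\Lambda+u)-U'_\Lambda(\omega_\Lambda).
\]
We claim that $\E\|u_{\Lambda,t}-u[h]_t\|_2^2\to0$ for each $t$. The Picard iterations converge geometrically, uniformly in $\Lambda$, so it suffices to prove this for each iterate. For a fixed bounded $\ell^2$-valued process $u$, we have $\tau_\Lambda(u)\to\tau(u)$ in probability in each coordinate, with the majorant $\delta\kappa*|u|$. The claim follows by induction from dominated convergence, the uniform Lipschitz bound on $\tau_\Lambda$, and the strong convergence of $\Gamma_\Lambda$.

Every loop current is of the form $d^*S$ as in Lemma \ref{lem:dual}, and $P_\Lambda S\to PS=dGj$. Applying the claim to $\omega_\Lambda^{sh_\Lambda}-\omega_\Lambda$ and using $\E F_\Lambda=0$, we pass from \eqref{Wfinite} to \eqref{Wformula}. Applying it to $\omega_\Lambda(\eta+\zeta)-\omega_\Lambda(\eta)$, with $\Sigma_\Lambda\zeta$ as the applied field, gives \eqref{shift}. Here we use that Cameron--Martin shifts preserve convergence in probability. \qed

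\subsection{Proof of Proposition \ref{prop:linear}}

\step1 Moments of $B$. View $B$ as a $6\times6$ matrix of convolution kernels, indexed by the coordinate planes. Its zeroth moment commutes with the coordinate reflections, so it is diagonal. It also commutes with the coordinate permutations, so it is a scalar $\bar b$. Lemma \ref{lem:B} gives $|\bar b|\lesssim\delta$. The inversion $x\mapsto-x$ preserves the orientation of $2$-cells, so each entry of $B$ is even in the difference of the centers. Hence every entry of $B':=B-\bar b$ has vanishing moments of order zero and one.

Let $\varphi$ satisfy $|\nabla^i\varphi|\lesssim g_{a+i}$ for $i\le2$, where $a\in\{2,3\}$. Then, entry by entry,
\begin{equation}\label{taylor}
|B'*\varphi|\lesssim g_{a+2}.
\end{equation}
To see this, subtract the first order Taylor polynomial at $x$ from $\varphi(x-y)$. The region $|y|\le|x|/2$ contributes at most $Cg_{a+2}(x)\sum_yg_7(y)|y|^2$, and its complement at most $Cg_{a+3}(x)$.

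By (A2), we may use \eqref{taylor} with $a=3$ for first differences of $G$. We may use it with $a=2$ for convolutions of two such differences. This yields
\begin{equation}\label{Bprime}
|B'h_e|+|(B')^*h_e|\lesssim g_5(\cdot-e),\qquad|(h_e,B'h_{e'})|\lesssim g_4(e-e').
\end{equation}

\step2 The mean field. Write $v=v_j$ and $\bar v=\E v$. Applying $\Pi$ to $v=h_j-\T bv$ gives $v=\bar v-\T\Pi bv$. Therefore $\E[bv]=B\bar v$ by \eqref{defB}. Applying $\E$ instead gives $\bar v=h_j-\Gamma B\bar v$.

Let $H:=(1+\Gamma B)^{-1}\Gamma=\Gamma(1+B\Gamma)^{-1}$. Since $\nn B\lesssim\delta$, Lemma \ref{lem:chain} gives $|H(x,y)|\lesssim g_{4-}(x-y)$. Since $\Gamma h_j=0$, we find
\[
\bar v=h_j-HB'h_j .
\]
With \eqref{Bprime} this proves \eqref{lin2}. The range of $H$ is orthogonal to $h_{j'}$, so
\[
(h_{j'},B\bar v)=\bar b\,(h_{j'},h_j)+(h_{j'},B'h_j)-\bigl((B')^*h_{j'},HB'h_j\bigr).
\]
The last two terms define $K$. Its kernel is bounded by $C(g_4+g_5*g_{4-}*g_5)\lesssim g_{4-}$, which proves \eqref{lin1}.

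\step3 Fluctuations. Let $g=g_{4-\varepsilon}$. Differentiating \eqref{neumann} gives $D_wv=-(1+\T b)^{-1}\T(D_wb)v$. By \eqref{resolvent} and Lemma \ref{lem:sens},
\[
|D_wv|_2(x)\lesssim\delta\sum_yg(w-y)\,g(x-y)\,|v|_2(y).
\]
With $1/q=1/2+\varepsilon/3$, the inequalities of Young and H\"older give
\[
\|g*f\|_{\ell^2}\lesssim\|f\|_{\ell^q}\lesssim\|(1+|\cdot-x|)^{2\varepsilon}f\|_{\ell^2}.
\]
We apply this to $f=g(x-\cdot)|v|_2$. Since $8-6\varepsilon\ge7$, the covariance inequality (A5) yields
\[
\E[v^2]\le\bar v^2+C\delta^2\,g_7*\E[v^2].
\]
The function $\E[v^2]$ is bounded and $g_7*g_7\lesssim g_7$. Iterating the inequality gives \eqref{lin3}. All three steps apply equally with $\T^*$ in place of $\T$. \qed

\subsection{Proof of Proposition \ref{prop:local}}

The symmetries follow from those of $\omega$ and the oddness of $U'$.

Let $u=u_{sj}$. By \eqref{response}, $(1+b\T)\tau(u)=s\,bh_j+N(u)$. On jointly stationary processes with the product $\E(\cdot,\cdot)$, the operator $b$ is symmetric and $\T^*$ is the adjoint of $\T$. Also $(1+b\T)^{-1}b=b(1+\T b)^{-1}$. Hence
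\[
\E(h_j,\tau(u))=s\,\E(h_j,bv_j)+\E(v_j^*,N(u)).
\]
Insert this and \eqref{lin1} into \eqref{Wformula}. Since $\|h_j\|_2^2=(j,Gj)/\beta$ for a loop current, we obtain \eqref{structure}.

The term $Kj$ satisfies \eqref{Alocal} by \eqref{lin1}. Put $g=g_{3-\varepsilon}$. By \eqref{pointwise}, the remaining part of $|A(e;j)-A(e;j')|$ is bounded by a multiple of
\[
\sum_{e'}|j(e')-j'(e')|\sum_xg(x-e)\,g(x-e')\,(\rho_j+\rho_{j'})(x).
\]
One of $|x-e|$ and $|x-e'|$ is at least $|e-e'|/2$, so
\[
g(x-e)g(x-e')\lesssim g(e-e')\bigl(g(x-e)+g(x-e')\bigr).
\]
Finally, $g*\rho_j\lesssim g_{2-2\varepsilon}*|j|\lesssim M$ by the growth condition, and likewise for $j'$. This proves \eqref{Alocal}. \qed

\subsection{Proof of Lemma \ref{lem:chain} and Corollary \ref{cor:det}}

Let $r=|x-y|/n$. If $r\le1$, the $\ell^p$ bounds suffice. Otherwise, let $I_0$ be multiplication by the indicator of $\{y\}$, and $I_i$ by that of the open ball of radius $ir$ around $y$. Since $I_n$ vanishes at $x$, telescoping gives
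\begin{equation}\label{exit}
Z_n\cdots Z_1(x,y)=\sum_{i=1}^n\Bigl(Z_n\cdots Z_{i+1}\,\bigl[(1-I_i)Z_iI_{i-1}\bigr]\,Z_{i-1}I_{i-2}\cdots Z_1I_0\Bigr)(x,y).
\end{equation}
The operator in square brackets only connects points at distance at least $r$. By Young's inequality, its norm from $\ell^{p'}$ to $\ell^p$ is at most
\[
C\nn{Z_i}\,\|g_4\mathbf 1_{|\cdot|\ge r}\|_{\ell^{p/2}}\lesssim\nn{Z_i}\,r^{-4+\varepsilon}.
\]
We estimate the factors to its right on $\ell^{p'}$ and those to its left on $\ell^p$. This proves the lemma.

Estimate \eqref{resolvent} follows from the lemma, \eqref{neumann} and Minkowski's inequality. The same proof covers Hilbert space valued $f$. Since $|h_j|\lesssim g_3*|j|$ by (A2), we get the bounds on $v_j$ and $v_j^*$. Next,
\[
u_j-u_{j'}=(1+\T\tilde b)^{-1}h_{j-j'}\qquad\text{with}\qquad\tilde b=\int_0^1U''\bigl(\omega+su_j+(1-s)u_{j'}\bigr)\ud s,
\]
which gives the bound on $u_j-u_{j'}$. The last bound in \eqref{pointwise} follows from $N(u_j)-N(u_{j'})=(\tilde b-b)(u_j-u_{j'})$, from \eqref{Ubounds}, and from $\kappa*\rho_j\lesssim\rho_j$. \qed

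\subsection{Proof of Lemma \ref{lem:sens}}

As in the preceding proof, $u[\Sigma\zeta]=(1+\T\tilde b)^{-1}\Sigma\zeta$ for an averaged Hessian $\tilde b$. By \eqref{shift} and \eqref{resolvent}, almost surely,
\[
|\omega_t(x)(\eta+\zeta)-\omega_t(x)(\eta)|\lesssim\sum_wg_{4-\varepsilon}(x-w)\,\|\zeta(w)\|_{\mathcal H_0}.
\]
Since $g_{4-\varepsilon}\in\ell^2$, the first claim follows from (A5). The second follows from the chain rule and \eqref{Ubounds}. \qed

\subsection{Proof of Lemma \ref{lem:B}}

The term $n=0$ of \eqref{defB} is bounded by $\delta\kappa$. Fix $n\ge1$ and times $t_0,\dots,t_n$, and write $b_i=b_{t_i}$. It suffices to show that
\begin{equation}\label{Bn}
\bigl|\E[b_0\Gamma\Pi b_1\cdots\Gamma\Pi b_n](x,y)\bigr|\le(C\delta)^{n+1}g_{8-}(x-y).
\end{equation}
Expanding each $\Pi=1-\E$ turns such a product into at most $2^n$ signed averages of ordinary products, in which some $b_i$ are evaluated on independent copies of $\eta$. So the deterministic bounds apply at the cost of a factor $2^n$. Powers of $n$ will also be absorbed into $C^{n+1}$.

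Let $r=|x-y|/(2n+1)$. If $r\le1$, then \eqref{Bn} follows from the $\ell^2$ bounds. Otherwise we apply \eqref{exit} to the $2n+1$ factors $b_i$ and $\Gamma$. The cutoffs are deterministic and commute with $\Pi$. If the bracket contains some $b_i$, its norm from $\ell^{p'}$ to $\ell^p$ is at most $C\delta\exp(-r/2)\lesssim\delta r^{-8}$, which is enough.

Suppose now that the bracket contains the $\Gamma$ that follows $b_{i-1}$, and call the bracket $\Gamma'$. This factor is followed by $\Pi$, and $\Pi$ is symmetric on $L^2(\mathbb P)$. The term therefore equals
\begin{equation}\label{covterm}
\sum_{x',y'}\Gamma'(x',y')\operatorname{Cov}\bigl(X(x,x'),Y(y',y)\bigr).
\end{equation}
Here $Y$ is the product from $b_i$ to $b_n$, including its cutoffs. The operator $X$ is the product from $b_0$ to $b_{i-1}$, with each $\Pi$ acting to the left.

We differentiate $X$ by the Leibniz rule. This is justified by first inserting indicators of large balls between the factors, which affects none of the bounds. We apply Lemma \ref{lem:sens} to the differentiated factor and Lemma \ref{lem:chain} to the products on its two sides. With $g=g_{4-\varepsilon}$, this gives
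\[
|D_wX(x,x')|\le(C\delta)^i\sum_ag(x-a)\,g(a-w)\,g(a-x').
\]
The same holds for $Y(y',y)$ with $(C\delta)^{n+1-i}$. By (A5), the modulus of \eqref{covterm} is at most
\[
(C\delta)^{n+1}\sum_{a,w,a'}g(x-a)g(a-w)g(w-a')g(a'-y)\sum_{x',y'}g(a-x')\,|\Gamma'(x',y')|\,g(y'-a').
\]
Since $\Gamma'$ only connects points at distance at least $r$, we have $|\Gamma'(x',y')|\lesssim r^{-4+3\varepsilon}g_{3\varepsilon}(x'-y')$. By (A1), the inner sum is $O(r^{-4+3\varepsilon})$ uniformly in $a$ and $a'$, and the outer sum is $O(g_{4-4\varepsilon}(x-y))$. This proves \eqref{Bn}. The order of the times played no role, so the argument also covers $\T^*$. \qed

\appendix
\section{Standard Estimates}\label{app:facts}

\begin{itemize}
\item[(A1)] On $\Z^n$ and for $a,a'>0$, we have $g_a*g_{a'}\lesssim g_{a+a'-n}$ if $a,a'<n<a+a'$. We have $g_a*g_{a'}\lesssim g_{\min\{a,a'\}}$ if $\max\{a,a'\}>n$.

\item[(A2)] Let a Fourier multiplier $m$ on $\Z^4$ be smooth away from $0$, with $|\partial^\alpha m(\xi)|\lesssim_\alpha|\xi|^{-a-|\alpha|}$ for all $\alpha$ and some $a<4$. By dyadic decomposition, its kernel is $O(g_{4-a})$. If $a=0$, it is bounded on $\ell^p$ for $1<p<\infty$ by Mikhlin's theorem. This applies with $a=0$ to the entries of $\Gamma$ and of $\Sigma=Q(1+\Delta/32)^{1/2}$.

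\item[(A3)] By \cite[Theorem 4.3.1]{LL},
\[
G(x)=\frac1{4\pi^2|x|^2}+O(|x|^{-4}),\qquad G_3(z)=\sum_{t\in\Z}G(z,t)=\frac1{4\pi|z|}+O(|z|^{-3}).
\]

\item[(A4)] Under a density proportional to $\exp(-\Phi)$ with $D^2\Phi\ge\frac12$, we have $\operatorname{Var}X\le2\,\E|\nabla X|^2$, see \cite{BL}.

\item[(A5)] Let $X\in L^2(\mathbb P)$ and $\lambda\in\ell^2$. Suppose that for each $\zeta\in\mathcal H$, almost surely, $|X(\eta+\zeta)-X(\eta)|\le\sum_w\lambda(w)\|\zeta(w)\|_{\mathcal H_0}$. Then $X$ lies in the Sobolev space $\mathbb D^{1,2}$ and $|D_wX|\le\lambda(w)$, see \cite[Section 5.11]{Bog}. For $X,Y\in\mathbb D^{1,2}$,
\[
|\operatorname{Cov}(X,Y)|\le\sum_w\|D_wX\|_{L^2}\|D_wY\|_{L^2}.
\]
This follows from $\operatorname{Cov}(X,Y)=\int_0^\infty\exp(-s)\,\E(DX,\mathcal P_sDY)_{\mathcal H}\ud s$, since the Mehler semigroup $\mathcal P_s$ acts as a contraction on each component.
\end{itemize}

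\section{Duality and Cluster Expansion}

We prove Lemma \ref{lem:dual}, dropping the subscript $\Lambda$ from $d,P,Q,\Gamma,\Sigma$ and $h$. For both boundary conditions the cochain complex of the cube is exact in degrees $1$, $2$ and $3$, over $\Z$ and over $\R$.

\step1 The monopole gas. Expanding each factor of \eqref{villain} in a Fourier series gives $W_\Lambda(j)=\mathcal Z(S)/\mathcal Z(0)$, where
\[
\mathcal Z(S)=\sum_{n\in S+\mathcal L}\exp\Bigl(-\frac{\|n\|_2^2}{2\beta}\Bigr),\qquad\mathcal L=\Z^{\Lambda_2}\cap\ker d^*.
\]
The lattice dual to $\mathcal L$ in $\ker d^*$ is $Q\Z^{\Lambda_2}$. By exactness, the map $Qm\mapsto q=dm$ identifies it with the closed integer $3$-forms. Moreover $(Qm,S)\equiv-(m,PS)$ modulo $\Z$. Poisson summation gives, up to a factor independent of $S$,
\[
\mathcal Z(S)=\exp\bigl(-\tfrac12\|h\|_2^2\bigr)\sum_{q}\exp\bigl(-2\pi^2\beta\|Qm\|_2^2+2\pi\mathrm i\sqrt\beta\,(m,h)\bigr),
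\]
where $m$ is any integer primitive of $q$. Since $\|Qm\|_2^2=\frac1{32}\|q\|_2^2+(m,\Gamma m)$, the sum equals
\begin{equation}\label{gas}
\E\sum_q\exp\Bigl(-\frac{\pi^2\beta}{16}\|q\|_2^2+2\pi\mathrm i\sqrt\beta\,(m,\omega)\Bigr),\qquad\omega=\Sigma\chi+h.
\end{equation}
Two integer primitives differ by $d\alpha$ with $\alpha$ integer, and $\sqrt\beta\,d^*\omega=j$ is integer. So the phase does not depend on the choice of $m$.

\step2 Polymers. Call two $3$-cells adjacent if they are faces of a common $4$-cell of $\Lambda$. A polymer is a nonzero closed integer $3$-form with connected support. Two polymers are incompatible if the union of their supports is connected. Every closed integer $3$-form is uniquely a sum of pairwise compatible polymers.

A polymer with no cell in $\partial\Lambda$ is an integer $1$-cycle on the dual lattice. Contracting it along the coordinate directions shows that it bounds an integer $2$-chain inside its dual bounding box, of $\ell^1$ norm at most $C\|q\|_1^2$. Let $\mathcal M(q)$ be the finite set of integer primitives in that box with least $\ell^1$ norm. This choice does not depend on $\Lambda$, and it commutes with lattice symmetries and with $q\mapsto-q$.

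The remaining polymers occur only for the free boundary condition. They are dual $1$-chains that end on the boundary of the surrounding dual cube. We close them by paths of length at most $C\|q\|_1$ in that boundary, fill the resulting cycle as above, and discard the dual cells in the boundary. We let $\mathcal M(q)$ consist of one such primitive, chosen so that $\mathcal M(-q)=-\mathcal M(q)$.

In all cases, each $m\in\mathcal M(q)$ is supported within distance $C\|q\|_1$ of $q$ and satisfies $\|m\|_1\le C\|q\|_1^3$. For an arbitrary real $2$-form $\omega$ define the activity
\[
\mathsf z_\omega(q):=\exp\Bigl(-\frac{\pi^2\beta}{16}\|q\|_2^2\Bigr)\frac1{|\mathcal M(q)|}\sum_{m\in\mathcal M(q)}\exp\bigl(2\pi\mathrm i\sqrt\beta\,(m,\omega)\bigr).
\]
The sum in \eqref{gas} is the polymer partition function with these activities.

\step3 The logarithm. We use the Koteck\'y--Preiss criterion \cite{KP} in the form given in \cite{Uel}. Suppose that $\sum_q|\mathsf z(q)|\exp(\|q\|_1)<\infty$, and that for each $q_1$ the same sum over the $q$ incompatible with $q_1$ is at most $\|q_1\|_1$. Then the partition function is the exponential of the absolutely convergent series
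\[
\sum_{n\ge1}\frac1{n!}\sum_{q_1,\dots,q_n}\phi(q_1,\dots,q_n)\prod_i\mathsf z(q_i).
\]
The Ursell coefficient $\phi$ depends only on the incompatibility graph, and vanishes unless that graph is connected. Moreover, for each $q_1$,
\[
\sum_{n\ge1}\frac1{(n-1)!}\sum_{q_2,\dots,q_n}|\phi(q_1,\dots,q_n)|\prod_{i\ge2}|\mathsf z(q_i)|\le\exp(\|q_1\|_1).
\]

At most $C^s$ polymers with $\|q\|_1=s$ contain a given cell. So for large $\beta$ the criterion holds for $\bar{\mathsf z}(q)=\exp(-\pi^2\beta\|q\|_1/32)$, and $|\mathsf z_\omega|\le\bar{\mathsf z}^2$. We define $-U_\Lambda(\omega)$ as the series with activities $\mathsf z_\omega$. It is real and even by the symmetry $q\mapsto-q$, and \eqref{convexrep} follows from Step 1.

Call $s=\sum_i\|q_i\|_1$ the size of a cluster. The clusters of size $s$ that contain a given cell have total absolute weight at most $\exp(-\pi^2\beta s/32)$. Each of them depends on $\omega$ only within distance $Cs$ of that cell, and each derivative costs a factor $C\sqrt\beta s^3$. Hence
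\[
|\partial_{x_1}\cdots\partial_{x_n}U_\Lambda|\le\sum_{s\ge\max\{1,\operatorname{diam}\{x_i\}/C\}}Cs^4\,(C\sqrt\beta s^3)^n\exp(-\pi^2\beta s/32).
\]
This gives smoothness and \eqref{Ubounds}. The clusters with no cell in $\partial\Lambda$ have the same weights as in $\Z^4$. All other clusters that affect a fixed cell $x$ have size at least $\operatorname{dist}(x,\partial\Lambda)/C$. This proves the uniform convergence of the derivatives and the properties of their limits. \qed

\end{document}
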